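\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Liouville integrable convex billiards that are not ellipses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Birkhoff conjecture asserts that an integrable convex billiard is an ellipse. It has been proved for smooth tables when integrability means a foliation by invariant curves near the boundary of the phase cylinder. We show that it is false for $C^2$ tables when integrability means the existence of a $C^\infty$ first integral whose differential is nonzero on an open dense set. In fact, every table of positive curvature is a $C^2$-limit of tables which are integrable in this sense and have positive topological entropy.
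\end{abstract}
\maketitle

\section{Introduction and the results}

\subsection{\bf Integrable billiards}
By a \emph{table} we mean a closed convex $C^2$ curve $\gamma\subset\R^2$ of positive curvature. The billiard map $T$ acts on the cylinder $\A$ of oriented lines crossing $\gamma$ and preserves the standard area $\mu$. The Birkhoff conjecture says that only ellipses are integrable, and its content depends on the meaning of that word.

Most results assume a foliation by rotational invariant curves. If all of $\A$ is foliated, the table is a circle \cite{B}. Bialy and Mironov \cite{BM} proved that a centrally symmetric $C^2$ table is an ellipse if it is foliated between the boundary and a curve of $4$-periodic orbits. Bialy and Tsodikovich \cite{BT} made this effective in terms of the closed set $\mathcal M\subset\A$ of locally maximizing orbits. Tables close to ellipses are treated in \cite{ADK,KS,Hu}. The recent preprints \cite{O1,O2} prove the conjecture for $C^\infty$ tables foliated in an arbitrarily thin collar of the boundary.

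The other classical meaning of integrability is the existence of a first integral. For integrals polynomial in the velocity the conjecture holds, see \cite{G} and the references there. For smooth integrals we use the following standard notion from the theory of geodesic flows \cite{BJ}.

\begin{definition}
A table is \emph{Liouville integrable} if there is a $C^\infty$ function $F$ on the space of oriented lines such that $F\circ T=F$ on $\A$, and $dF\ne0$ on an open dense subset of $\A$.
\end{definition}

Ellipses have this property. As far as we know, no other table was known to have it.

\subsection{\bf The main result}
An \emph{island} is a closed disc $\Delta\subset\A$ with two properties. Its images are pairwise disjoint until $T^q\Delta=\Delta$. Some smooth chart, defined on a neighbourhood of $\Delta$, takes $\Delta$ to a round disc and $T^q$ to an irrational rotation.

\begin{theorem}\label{main}
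Every $C^2$-neighbourhood of every table contains a table $\gamma$ with the following properties.
\begin{enumerate}[(a)]
\item $\gamma$ is Liouville integrable. An open dense subset of $\A$ is a union of periodic open discs, on each of which the return map is smoothly conjugate to an irrational rotation.
\item $\gamma$ is $C^\infty$ on an open dense subset of itself.
\item $T$ has positive topological entropy. In particular, $\gamma$ is not an ellipse.
\item The set $\mathcal M$ of locally maximizing orbits is nowhere dense.
\end{enumerate}
\end{theorem}

Thus in the smoothness class of \cite{BM,BT} a smooth first integral gives no rigidity at all. Item (d) explains why the methods of these papers do not apply to such tables.

\begin{remarks}
\begin{enumerate}
\item The tables are only $C^2$, and we do not claim that $\{dF\neq0\}$ has full measure. We do not know whether either point can be improved. The theorem also leaves open whether a foliation of an arbitrary annulus by rotational curves forces an ellipse.
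\item Treschev \cite{T} proposed billiards conjugate to a rotation near one periodic orbit, and constructed formal solutions. Integrable geodesic flows of positive entropy were found by Bolsinov and Taimanov \cite{BoT}.
\end{enumerate}
\end{remarks}

\subsection{\bf The method}
We insert islands one at a time, and never change the arcs which an earlier island hits. The difficulty is that a perturbation of an arc affects all lines through it. Hence the closing lemma for area-preserving maps \cite{AI} is not available, and every island blocks perturbations for a whole strip of $\A$.

Section \ref{s2} introduces an escape condition which keeps the blocked arcs harmless. Section \ref{s3} proves a closing lemma with prescribed support, using random tables. Its key point is that the impact points of a typical trajectory approach each other only subexponentially fast. The other ingredients are versions of arguments of Furstenberg \cite{F} (in the $L^2$ form, cf.\ \cite{SVW}) and Wegner \cite{W}, and Katok's theorem \cite{K}. In Section \ref{s4} the periodic orbit is made elliptic, in the spirit of Newhouse \cite{N}. It is then put in general position, in the spirit of Petkov and Stoyanov \cite{PS}, and turned into an island by the Nash--Moser theorem.

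\section{Tables with finitely many islands}\label{s2}

\subsection{Jacobi fields}
Let $z_n=T^nz$. The $n$-th \emph{impact} is the reflection of $z_n$ into $z_{n+1}$. Denote its position by $s_n$, its angle by $\delta_n\in(0,\pi)$, the curvature there by $\kappa_n$, and the length of the following chord by $L_n$. The arclength variations $\xi_n$ of the impacts satisfy the Jacobi equation (see \cite{B,BT})
\begin{gather*}
(H\xi)_n:=b_{n-1}\xi_{n-1}+a_n\xi_n+b_n\xi_{n+1}=0,\\
b_n=\frac{\sin\delta_n\sin\delta_{n+1}}{L_n},\qquad
a_n=\sin^2\delta_n\Big(\frac1{L_{n-1}}+\frac1{L_n}\Big)-2\kappa_n\sin\delta_n .
\end{gather*}
Let $B_{ij}$ be the value at $j$ of the Jacobi field with $\xi_i=0$ and $b_i\xi_{i+1}=1$. Impacts $i<j$ are \emph{conjugate} if $B_{ij}=0$. Consecutive impacts never are.

Changing $\kappa_t$ without moving the orbit inserts into $DT$ a shear, whose axis is tangent to the pencil of lines through the impact point. For a field with given data before $t$, and for $j>t$, the value $\xi_j$ is affine in $\kappa_t$, with
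\begin{equation}\label{slope}
\partial\xi_j/\partial\kappa_t=2\sin\delta_t\,\xi_t\,B_{tj}.
\end{equation}

For a smooth table $\gamma(s)$ with outer normal $\mathbf n$, put $\gamma_g=\gamma+g\mathbf n$. We keep $s$ as the parameter on $\gamma_g$.

\subsection{Admissible pairs}
Let $\gamma$ be $C^\infty$. Let $D$ be a finite, possibly empty, disjoint union of islands, invariant under $T$ and under reversal of the orientation of lines. Let $K\subset\gamma$ be the compact set of impact points of $D$. Points and impacts outside $K$ are called \emph{free}. By enlarging the islands slightly we get arbitrarily thin invariant neighbourhoods $D^+$ of $D$, called \emph{collars}.

\begin{definition}
The pair $(\gamma,D)$ is \emph{admissible} if
\begin{itemize}
\item[$(\star)$] the forward orbit of every line in $\A\setminus D$ has two free impacts which are not conjugate.
\end{itemize}
\end{definition}

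Every pair $(\gamma,\emptyset)$ is admissible.

\begin{lemma}\label{open}
Let $(\gamma,D)$ be admissible.
\begin{enumerate}[(a)]
\item For every collar $D^+$ there is a finite union $J\neq\gamma$ of open arcs, with $\bar J\cap K=\emptyset$, such that the forward orbit of every line outside $\operatorname{int}D^+$ has two non-conjugate impacts in $J$.
\item For every compact $J'\subset\gamma\setminus K$, the pair $(\gamma_g,D)$ is admissible for all smooth $g$ supported in $J'$ with $\|g\|_{C^2}$ small enough.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a closed free arc. There is $\delta_0>0$ such that, in all smooth tables $C^2$-close to $\gamma$, an orbit with $\sin\delta_n<\delta_0$ for all $n\ge0$ has two consecutive impacts on this arc. Indeed, its chords are short, and by Lazutkin's invariant curves \cite{L} their lengths are bounded below.

It remains to consider lines with $\sin\delta\ge\delta_0$. Those outside $\operatorname{int}D^+$ form a compact set. Having two non-conjugate free impacts is open in the line and in the $C^2$ table. This gives (a), with $J$ containing the fixed arc. It also gives (b), if we take a collar with no impacts in $J'$, since orbits in that collar do not change.
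\end{proof}

The inductive step is the following.

\begin{theorem}\label{step}
Let $(\gamma,D)$ be admissible, $V\subset\A\setminus D$ open and nonempty, and $\eps>0$. There is an admissible pair $(\gamma',D')$ such that $\|\gamma'-\gamma\|_{C^2}<\eps$, $\gamma'=\gamma$ near $K$, the islands of $D$ are islands of $D'$, and $D'$ meets $V$.
\end{theorem}

We shrink $V$ so that $\bar V$ is compact in $\A\setminus D$. We fix a collar $D^+$ disjoint from $\bar V$, and a set $J$ as in Lemma \ref{open}(a).

\section{Closing an orbit}\label{s3}

An impact of a periodic orbit is \emph{simple} if its point is hit only once per period.

\begin{proposition}\label{closing}
For every nonempty open $V_0\subset V$ there are smooth $g$ supported in $\bar J$, arbitrarily small in $C^2$, such that $\gamma_g$ has a periodic orbit through $V_0$ with at least three impacts in $J$, one of them simple and not perpendicular.
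\end{proposition}

\subsection{Random tables}
Fix $\alpha=1/100$ and a small $\eps>0$. A \emph{cell} $Q$ is an interval $[x-3r,x+3r]\subset J$ with $r=r_Q\in\{1,\frac12,\frac14,\dots\}$ and $x=x_Q\in r\mathbb Z$. Let $\phi$ be smooth, supported in $(-3,3)$, and equal to $1$ on $[-2,2]$. Let $\chi\in C^3$ be comparable to $\operatorname{dist}(s,\gamma\setminus J)^4$. Put
\[
g=u+\eps\zeta_*\chi+\eps\sum_Q r_Q^{2+\alpha}\phi(y)\,(\zeta_{Q0}+\zeta_{Q1}y+\zeta_{Q2}y^2),\qquad y=\frac{s-x_Q}{r_Q},
\]
where all the $\zeta$'s are independent and uniform in $[-1,1]$. Then $\|g-u\|_{C^{2,\alpha}}\le C\eps$. The function $u$ will be chosen in Lemma \ref{exponent}. Until then it is any smooth function supported in $J$ such that, for some $w\in(0,1)$,
\begin{equation}\label{u}
\|u\|_{C^2}\le C\eps,\qquad |u'|\le Cw,\qquad |u'''|\le C/w .
\end{equation}
In the estimates below, the positive constants $c,C$ may depend on $\eps$, but \emph{not on $u$ or $w$}. The parameter $\eta>0$ is small, and constant factors are absorbed in powers of $\eta$.

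Impacts in $J$ are called \emph{visits}. In this section the indices of $s_t,\delta_t,\kappa_t,B_{ij}$ count visits only. Let $\PP$ be the finite measure $d\mu(z)\,d\mathrm{Prob}(g)$ on pairs $(g,z)$ such that the impact of $z$ in $\gamma_g$ is a visit. It is invariant under the shift to the next visit and under time reversal. A quantity $X\geq0$ has a \emph{polynomial tail} if $\PP(X<\tau)\le C\tau^c$ for all $\tau>0$.

A \emph{step} is the part of a trajectory between two successive visits. It is \emph{$\eta$-regular} if all its impacts, including its ends, have $\sin\delta\ge\eta$ and distance at least $\eta$ from $\partial J$. By area preservation, the first step is irregular only on a set of measure $O(\eta)$.

The last line of a step is the image of its first line under a power $T^j$ of the unperturbed map. On an $\eta$-regular step, the derivatives of $T^j$ up to order four are at most $\eta^{-C}$. In $D^+$ they are bounded, because a power of $T$ is conjugate to a rotation there. Outside $D^+$, by the proof of Lemma \ref{open}, all but boundedly many impacts have $\sin\delta<\delta_0$, and these make less than one turn. The bound then follows from Lazutkin's coordinates, in which $T(x,y)=(x+y+O(y^3),\,y+O(y^4))$. Consequently, lines within $\eta^C$ of the first line also start regular steps, with the same $j$.

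\begin{lemma}\label{one}
$|B_{01}|$ and $|s_0-s_1|$ have polynomial tails.
\end{lemma}

\begin{proof}
Fix the first line of the step and all coefficients except $\zeta_*$. Then all lines of the step are fixed. Write the derivative of $T^j$ as a unimodular matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, using transverse displacement and angle at the two ends as coordinates. Then $|b|=|B_{01}|\sin\delta_0\sin\delta_1$.

When $\zeta_*$ increases, the start of the step moves back by $t_0$ and its end moves forward by $t_1$. On a regular step both speeds lie in $[\eta^C,\eta^{-C}]$. The entry $b$ becomes $b+at_0+dt_1+ct_0t_1$. If $|bc|\le\frac12$, then $ad\ge\frac12$, so $a$ and $d$ have the same sign and $|\partial b/\partial\zeta_*|\ge\eta^C$. Working on intervals of $\zeta_*$ of length $\eta^C$, we get $\PP(|B_{01}|<\tau)\le C\eta+\eta^{-C}\tau$. Take $\eta$ to be a small power of $\tau$.

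Next fix $g$ and $s_0$. On regular steps, $s_1$ is a function of $\delta_0$ with $C^2$ norm at most $\eta^{-C}$ and with derivative comparable to $B_{01}\sin\delta_0$. The second tail follows in the same way.
\end{proof}

Let $B^\circ_{02}$ be the value of $B_{02}$ when $u''(s_1)$ is replaced by $0$ in the formula for $\kappa_1$. Let $Z_\eta$ be the event that the two steps from visit $0$ to visit $2$ are $\eta$-regular and that $|B_{01}|,|B_{12}|,|B_{02}|,|B^\circ_{02}|\ge\eta$.

\begin{lemma}\label{pair}
For each $g$ and $0\le i<j\le2$, the image of $\mu|_{Z_\eta}$ under $(s_i,s_j)$ has density at most $\eta^{-C}$.
\end{lemma}

\begin{proof}
The Jacobian is comparable to $B_{ij}$, so it suffices to bound the number of preimages by $\eta^{-C}$. Divide $Z_\eta$ into $\eta^{-C}$ pieces, on each of which the first lines of both steps vary by at most $\eta^C$. If $j=i+1$, the map is injective on each piece by its $C^2$ bound.

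For $(i,j)=(0,2)$, the preimages in a piece are critical points of the total length $f(s)$ of the two steps, as a function of the middle point. We have $f''=f_0+f_1u''$, where $f_0$ is $\alpha$-H\"older and $f_1$ is Lipschitz, both with norms at most $\eta^{-C}$. At a critical point, $|f''|$ and $|f_0|$ are comparable to $|B_{02}/B_{01}B_{12}|$ and $|B^\circ_{02}/B_{01}B_{12}|$. If the pieces are small enough, $|f_0|\ge\eta^C$ throughout.

By \eqref{u} and integration by parts, $|\int f_1u''|\le w\eta^{-C}$ over every subinterval. Hence all critical points lie in an interval of length $w\eta^{-C}$. Over a distance $r$ the function $f''$ varies by at most $\eta^{-C}(r^\alpha+r/w)$. So the critical points in $Z_\eta$ are $w\eta^C$-separated.
\end{proof}

\subsection{Distances between the visits}
Let $W$ be a finite interval of visits and $0<r\le1$. A visit $t\in W$ is \emph{$r$-clean in $W$} if $s_t$ is at distance at least $r$ from $\gamma\setminus J$ and from the other visits of $W$. A clean visit makes the past and the future partly independent.

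\begin{lemma}\label{cut}
Let $\mathcal C$ be the event that $t$ is $r$-clean in $W$, and let $\mathcal C_\eta=\mathcal C\cap\{|\cos\delta_t|\ge\eta\}$. All indices below lie in $W$.
\begin{enumerate}[(a)]
\item If $i<t<j$, then $\PP(\mathcal C_\eta,\ |s_i-s_j|<\tau)\le\eta^{-C}r^{-3-2\alpha}\tau$.
\item If $0\in W$, $0\le i<i'\le2<t$ and $j,j'>t$, then
\[\PP(\mathcal C_\eta,\ Z_\eta,\ |s_i-s_j|<\tau,\ |s_{i'}-s_{j'}|<\tau)\le\eta^{-C}r^{-3-2\alpha}\tau^2 .\]
\item Suppose $\kappa^*$ depends only on $u$, on the lines and points of the trajectory over $W$, and on the curvatures at its impacts other than $t$. Then $\PP(\mathcal C,\ |\kappa_t-\kappa^*|<\tau)\le Cr^{-\alpha}\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\mathcal C$ there is a cell $Q$ with $r/20<r_Q\le r/10$ and $|s_t-x_Q|\le r_Q$ which contains no other visit of $W$. We sum over the $O(1/r)$ cells of this size. Fix $Q$, and let $g^Q$ be $g$ with the three coefficients of $Q$ set to zero. Let $z^-$ and $z^+$ be the lines arriving at and leaving the visit $t$. By shift invariance we may integrate over $z^-$. Within $W$, the past is the orbit of $z^-$ and the future is the orbit of $z^+$, both in the table $\gamma_{g^Q}$. Given $g^Q$, each of $z^\pm$ lies in a set of area $O(r)$.

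Fix $g^Q$, $z^-$ and $\zeta_{Q2}$. The position of the impact along $z^-$ and the normal there determine $s_t,g(s_t),g'(s_t)$, and hence $\zeta_{Q0},\zeta_{Q1}$. The Jacobian of the map from $(\zeta_{Q0},\zeta_{Q1})$ to position and normal is comparable to $r^{3+2\alpha}/\sin\delta_t$. As a function of position and normal, it does not depend on $\zeta_{Q2}$.

The further map to $z^+$ is injective, with Jacobian $2|\sin2\delta_t|$. So on $\mathcal C_\eta$ the conditional density of $z^+$ is at most $C\eta^{-1}r^{-3-2\alpha}$. Now integrate first over $z^-$, with $z^+$ fixed, so that $s_j$ and $s_{j'}$ are fixed. By area preservation for $\gamma_{g^Q}$, the relevant $z^-$ have area $O(\tau)$ in (a). By Lemma \ref{pair}, they have area at most $\eta^{-C}\tau^2$ in (b). This proves (a) and (b).

For (c), use position, normal and $\zeta_{Q2}$ as coordinates. When only $\zeta_{Q2}$ varies, the trajectory and $\kappa^*$ are fixed, and $\kappa_t$ is affine with slope comparable to $r^\alpha$. Meanwhile $\zeta_{Q0},\zeta_{Q1}$ stay in a bounded box. The claim follows from Fubini's theorem.
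\end{proof}

\begin{lemma}\label{short}
For each fixed $n\ge1$, the quantities $|s_0-s_n|$ and $|B_{0n}|$ have polynomial tails. So does $|B^\circ_{02}|$.
\end{lemma}

\begin{proof}
We use induction, starting from Lemma \ref{one}. For $n\ge2$, visit $1$ is $r$-clean in $[0,n]$ outside a set of measure $Cr^c$. Apply Lemma \ref{cut}(a) to $s_0-s_n$. By \eqref{slope}, $B_{0n}$ is affine in $\kappa_1$ with slope $2\sin\delta_1B_{01}B_{1n}$, so Lemma \ref{cut}(c) applies to it, and likewise to $B_{02}^\circ$. Take $r$ and $\eta$ to be small powers of $\tau$.
\end{proof}

Let $p(l,\tau)$ be the measure of the event that none of the visits $0,1,2$ is $\tau$-clean in $[-l,l+2]$.

\begin{lemma}\label{gaps}
For $l\ge2$ and $0<\tau<1$,
\[p(l,\tau)\le\exp(C\log^2l)\;\tau^{c/l^{0.9}} .\]
\end{lemma}

\begin{proof}
For bounded $l$ this follows from Lemma \ref{short}. Let $l$ be large, and suppose none of the three visits is clean. Outside a set of measure $C\tau^c$, each of them is $\tau$-close to a \emph{partner} in $[-l,l+2]\setminus[-8,10]$. Two of the three partners lie on the same side. By time reversal we may assume that they are $j,j'>10$, with $j\le j'$.

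Suppose $j\le l/2$. Outside a set of measure $p(\lceil l/4\rceil,r)$, one of the three visits starting at $\lfloor j/2\rfloor$ is $r$-clean in $[0,j]$. Apply Lemma \ref{cut}(a) with $r=\tau^{5/16}$.

Suppose $j>l/2$. Outside a set of measure $p(\lceil l/2\rceil+2,r)$, one of the three visits ending at $\lfloor l/2\rfloor$ is $r$-clean in $[0,l+2]$. Apply Lemma \ref{cut}(b) with $r=\tau^{5/8}$. The complement of $Z_\eta$ has measure at most $C\eta^c$ by Lemma \ref{short}.

We have $\frac5{16}(3+2\alpha)<1$ and $\frac58(3+2\alpha)<2$. Taking $\eta$ to be a small power of $\tau$ and summing over the indices, we get
\[
p(l,\tau)\le Cl\,p\big(\lceil l/4\rceil,\tau^{5/16}\big)+2p\big(\lceil l/2\rceil+2,\tau^{5/8}\big)+Cl^2\tau^c .
\]
Since $4^{0.9}>16/5$ and $2^{0.9}>8/5$, the lemma follows by induction on $l$.
\end{proof}

\subsection{Positive exponents}
Let $A_{i,j}\in SL_2(\R)$ be the derivative of the map from the line arriving at visit $i$ to the line arriving at visit $j$. By the bounds on regular steps, $\log\|A_{0,1}\|$ is integrable. Let $\lambda\ge0$ be the Lyapunov exponent of this cocycle.

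\begin{lemma}\label{glue}
For all $m\ge2$,
\[
\int\Big(\log\|A_{-m,0}\|+\log\|A_{6,m+6}\|-\log\|A_{-m,m+6}\|\Big)_+d\PP\le Cm^{0.95}.
\]
\end{lemma}

\begin{proof}
By the singular value decomposition,
\[\|A_{-m,m+6}\|\ge\|A_{-m,0}\|\,\|A_{6,m+6}\|\,|X|,\]
where $X$ is the Wronskian of two Jacobi fields $\xi,\upsilon$. The field $\xi$ has unit data on the line arriving at visit $0$, determined by $A_{-m,0}$. The field $\upsilon$ has unit data on the line arriving at visit $6$, determined by $A_{6,m+6}$.

Outside a set of measure $2p(m+6,r)$, there are visits $t\in\{0,1,2\}$ and $t'\in\{3,4,5\}$ which are $r$-clean in $[-m,m+5]$. Outside a further set of measure $C\eta^c$, the steps from visit $-1$ to visit $6$ are $\eta$-regular and $|B_{tt'}|\ge\eta$. Then the data of both fields at these visits have size between $\eta^{C}$ and $\eta^{-C}$.

If $|\xi_t|$ is below a large power of $\eta$, then $|\xi_{t'}|\ge\eta^C$, because $|B_{tt'}|\ge\eta$. Otherwise $\xi_{t'}$ is affine in $\kappa_t$ with slope at least $\eta^C$ in modulus, by \eqref{slope}. By Lemma \ref{cut}(c), for $\sigma\le\eta^C$ we have $|\xi_{t'}|\ge\sigma$ outside a set of measure $\eta^{-C}r^{-\alpha}\sigma$.

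If now $|\upsilon_{t'}|$ is below $\sigma$ times a large power of $\eta$, then $|X|\ge\sigma\eta^C$. Otherwise $X$ is affine in $\kappa_{t'}$ with slope $\pm2\sin\delta_{t'}\xi_{t'}\upsilon_{t'}$, of modulus at least $\sigma^2\eta^C$, and Lemma \ref{cut}(c) applies again.

Taking $\sigma=\tau^{1/4}$, and $r,\eta$ small powers of $\tau$, we get $\PP(|X|<\tau)\le2p(m+6,\tau^c)+C\tau^c$. By Lemma \ref{gaps}, $\int\log_+(1/|X|)\,d\PP\le Cm^{0.9}\log^2m$.
\end{proof}

\begin{lemma}\label{exponent}
For every $\theta>0$ there is $u$ satisfying \eqref{u} such that $\PP(\lambda=0)<3\theta$.
\end{lemma}

\begin{proof}
\emph{Growth over a finite time.} First take $u=0$. Call a step \emph{good} if it is $\eta$-regular and $|B_{t,t+1}|\ge\eta$. By invariance and Markov's inequality we can fix $\eta$ so that, for every $m$, at least half of the first $m$ steps are good outside a set of measure $\theta$.

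Cut $J$ into intervals $I$ of length about $\sqrt w$, and put
\[u=\eps w^2\sum_I\chi_I(s)\cos(s/w+\vartheta_I).\]
Here $\chi_I$ is a cutoff supported in $I$ which differs from $1$ only within $w^{3/4}$ of its ends. The phases $\vartheta_I$ are independent and uniform. This $u$ satisfies \eqref{u}. We include the phases in $\PP$.

Fix $m$ and let $w\to0$. The trajectory tends to the one with $u=0$, whose visits are almost surely distinct by Lemma \ref{short}. So, outside a set of small measure, the visits fall in different intervals $I$, at points where $\chi_I=1$. Up to $O(w^2)$, the position of a visit does not depend on its own phase or on later ones. Hence $A_{0,m}$ converges in law to a product $A$ obtained from the one with $u=0$ by inserting independent shears at the visits. The parameter of each shear is a nonzero multiple of $\cos\vartheta$.

Let $\pi$ be the unitary representation of $SL_2(\R)$ on $L^2(\R^2)$. Consider a good step together with the two shears at its ends. The mean of $\pi$ over these shears has norm at most $1-c_0$, where $c_0=c_0(\eta)>0$. Otherwise there would be almost invariant unit vectors $f$. The measures $|f|^2dx$, projected to $\R P^1$, would accumulate on a probability measure invariant under two nontrivial unipotent matrices. Their fixed points are different, as the two visits are uniformly non-conjugate. No such measure exists.

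For the indicator $f$ of the unit disc we have $\langle\pi(A)f,f\rangle\ge c\|A\|^{-1}$. Using good steps with disjoint ends, we see that the mean of $\|A\|^{-1}$ over the shears is at most $C(1-c_0)^{m/4}$. Therefore there is $c_1=c_1(\theta)>0$ such that, for all large $m$ and then all small $w$,
\begin{equation}\label{start}
\PP\big(\log\|A_{0,m}\|<c_1(m+6)\big)<2\theta .
\end{equation}
We fix phases for which this holds.

\emph{Infinite time.} Put $m_0=m$, $m_{j+1}=2m_j+6$ and $f_j=(m_j+6)^{-1}\log\|A_{0,m_j}\|\geq0$. The set $N=\{\lambda=0\}$ is shift invariant, so Lemma \ref{glue} gives
\[\int_Nf_{j+1}\,d\PP\ge\int_Nf_j\,d\PP-Cm_j^{-0.05}.\]
By the subadditive ergodic theorem, $\int_Nf_j\,d\PP\to0$. Thus $\int_Nf_0\,d\PP\le Cm^{-0.05}$, with $C$ independent of $w$. Together with \eqref{start} this gives $\PP(N)<2\theta+Cm^{-0.05}/c_1$. Take $m$ large.
\end{proof}

\subsection{The periodic orbit}
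We use Katok's closing lemma in the following form (\cite{K}, \cite[Chapter 15]{BP}). Let $f$ be a $C^{1+\alpha}$ diffeomorphism of a compact surface, preserving a measure with nonzero exponents. Every set of positive measure contains a set $\Lambda$ of positive measure for which there is $a>0$ with the following property. Given $\eps'>0$, if $x,f^nx\in\Lambda$ are close enough, then there is a hyperbolic point $x'=f^nx'$ with
\[\operatorname{dist}(f^jx,f^jx')\le\eps'e^{-a\min(j,n-j)},\qquad0\le j\le n.\]

This applies to $C^{2,\alpha}$ tables. Indeed, the direction $\Theta(s,s')\in\R/\pi\mathbb Z$ of a chord is a $C^{1,\alpha}$ function on the torus of pairs, with nonvanishing partial derivatives even on the diagonal. So the reflection law $\Theta(s,s')+\Theta(s',s'')=2\Theta(s',s')$ defines a $C^{1,\alpha}$ diffeomorphism of this torus.

\begin{proof}[Proof of Proposition \ref{closing}]
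After shrinking $V_0$, its lines have a common number of impacts outside $\bar J$ and then arrive at a visit. Replace $V_0$ by the set of these arriving lines, which does not depend on $g$. Apply Lemma \ref{exponent} with $3\theta<\mu(V_0)$. By Lemma \ref{gaps} and the Borel--Cantelli lemma, for almost every $(g,z)$ and all large $l$:
\begin{itemize}
\item among any three consecutive visits in $[0,l]$, one is $e^{-l^{0.95}}$-clean in $[0,l]$;
\item all visits in $[0,l]$ have $|\cos\delta|\ge l^{-3}$.
\end{itemize}
Choose $g$ for which this holds almost everywhere and the exponent is positive on a subset of $V_0$ of positive measure. Take $\Lambda$ in this subset, a typical $z\in\Lambda$, and a very large time $n$ of close return to $\Lambda$. Katok's lemma gives a hyperbolic periodic orbit through $V_0$.

The first $n$ impacts of $z$ include $l\ge c(z)n$ visits, so at least $l/4$ of them are clean. Apart from the first and last $n^{0.96}$ impacts, closing moves the impacts by much less than $e^{-l^{0.95}}$. Hence the clean visits in the middle part remain non-perpendicular, and remain different from all other impacts of the middle part. At most $2n^{0.96}$ of them can coincide with an impact of the two end parts. So one of them is simple.

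The orbit and its stated properties persist when $g$ is approximated in $C^2$ by a smooth function supported in $\bar J$. Finally, $\|g\|_{C^2}\le C\eps$ with $C$ independent of $\eps$.
\end{proof}

\section{From a periodic orbit to an island}\label{s4}

All perturbations in this section are small enough to preserve admissibility, by Lemma \ref{open}(b).

\subsection{An elliptic orbit}
\begin{proposition}\label{elliptic}
Proposition \ref{closing} holds for $V_0=V$ with an elliptic periodic orbit.
\end{proposition}

\begin{proof}
Let $X$ be the closure of the open set $U=\bigcup_nT^nV$. It is compact by Lazutkin's theorem, and it misses $\operatorname{int}D^+$.

The set $X$ is not uniformly hyperbolic. If it were, periodic points would be dense in $U$ by recurrence and shadowing, and their stable and unstable manifolds would lie in $U$. By continuity, $X$ would contain the local stable and unstable manifolds of all its points. So $X$ would be open, which is impossible.

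Since $T|_X$ is chain recurrent, Selgrade's theorem \cite{S} says that the absence of bounded tangent orbits would imply hyperbolicity. Hence some orbit in $X$ carries a bounded Jacobi field $\xi\ne0$. By compactness, every sufficiently long segment of this orbit contains two impacts $i<j$ in $J$ with $|B_{ij}|$ bounded below.

Take such a pair far in the past. Replace $\xi_n$ by $0$ for $n\le i$ and by $\xi_jB_{in}/B_{ij}$ for $i\le n\le j$. Truncate similarly far in the future. The resulting sequence $\tilde\xi$ has finite support. The sequence $H\tilde\xi$ is supported at four impacts in $J$ and is bounded by a constant times the size of $\xi$ near them.

Let $P$ be the diagonal operator with entry $2\sin\delta_n$ at impacts in $J$, and $0$ elsewhere. Write $H\tilde\xi=P^{1/2}v$, with $v$ supported at the four impacts. Given $\lambda_0>0$, we can arrange that
\begin{equation}\label{weyl}
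\|v\|_{\ell^2}<\lambda_0\|P^{1/2}\tilde\xi\|_{\ell^2}.
\end{equation}
This is clear if $\|P^{1/2}\xi\|=\infty$. Otherwise $\xi$ tends to zero along the impacts in $J$. The non-conjugate pairs then show that $\xi_n\to0$ as $|n|\to\infty$ and that $P^{1/2}\xi\ne0$, so \eqref{weyl} can again be arranged.

This construction involves a finite orbit segment, and it is stable under small changes of the segment and $C^2$-small changes of the table. Since $U$ is dense in $X$, it applies to all orbits through some open $V_0\subset V$. Proposition \ref{closing} therefore gives a periodic orbit for which \eqref{weyl} holds.

Add $\lambda$ to the curvature at all impact points of this orbit in $J$, without moving the orbit. This costs $O(\lambda)$ in $C^2$, and replaces $H$ by $H-\lambda P$. Suppose the orbit were hyperbolic for all $|\lambda|\le\lambda_0$. Then all these operators would be invertible on $\ell^2(\mathbb Z)$, and the self-adjoint operator $P^{1/2}H^{-1}P^{1/2}$ would have norm at most $1/\lambda_0$. This contradicts \eqref{weyl}. So for some $|\lambda|\le\lambda_0$ the monodromy $M$ has $|\operatorname{tr}M|\le2$.

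It remains to treat $|\operatorname{tr}M|=2$. The logarithmic derivative of $M$ in $\lambda$ is the Hamiltonian matrix of the form $\pm\sum P_n\xi_n^2$ on Jacobi fields, summed over a period. This form is definite, since the orbit has two non-conjugate impacts in $J$. Hence a small change of $\lambda$ in a suitable direction makes $M$ elliptic.
\end{proof}

\subsection{General position}
Let $O$ be this elliptic orbit, $q$ its period, $\bar O$ the reversed orbit, and $E$ the set of its free impact points. An orbit with a perpendicular impact retraces itself. Since $O$ has a simple non-perpendicular impact, it has no perpendicular impacts, and $O\ne\bar O$.

\begin{proposition}\label{general}
After an arbitrarily $C^2$-small smooth perturbation with compact support in $\gamma\setminus K$, the following hold. The orbit $O$ avoids $\partial K$, all its free impacts are simple, and no orbit other than $O$ and $\bar O$ has three impacts in $E$.
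\end{proposition}

\begin{proof}
\emph{Simple impacts.} Take a line close to the one leaving the given simple impact, and follow it through $q-1$ reflections, in a slightly perturbed table. The last line crosses the first one near that impact. We can close up the segment by a small change of the table on a fixed arc about that point.

A generic initial line avoids $\partial K$, so we may assume that $O$ does. Next take a set $J$ as in Lemma \ref{open}(a) for the present table, containing $E$. Apply Lemma \ref{short} with $u=0$ and tiny $\eps$, and approximate by a smooth table. This gives a nearby segment whose free impact points are distinct. We close it up as before.

\emph{Free parameters.} The lines leaving the points of $E$ can now be varied independently. Each point of $E$ is placed at the intersection of the two adjacent lines, with the bisecting normal. Suppose two successive free impacts are conjugate. Slide the second along the line arriving at it. As in Lemma \ref{one}, this changes $b=0$ at the rate $d\ne0$. So we may assume that successive free impacts are never conjugate.

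Consequently the positions $(P_e)_{e\in E}\in(\R^2)^E$ can be varied freely, by perturbations supported in arbitrarily small arcs about $E$. Let $e^-$ and $e^+$ be the predecessor and successor of $e$ in $E$. The three are distinct, because $|E|\ge3$. The normal $n_e$ depends only on $P_{e^-},P_e,P_{e^+}$, and it is a submersion as a function of either $P_{e^\pm}$. It does not change when $P_{e^+}$ slides along its arriving line.

\emph{Other orbits.} Consider the Baire space of small smooth perturbations supported in $\bar J$. Let $\mathcal B_N$ be the set of those having an orbit segment with the following properties:
\begin{itemize}
\item it has at most $N$ chords, starts at $e'\in E$, passes through $e\in E$, and ends at $e''\in E$;
\item its other impacts are at distance at least $1/N$ from $E$;
\item all its impacts have $\sin\delta\ge1/N$, and its lines are at distance at least $1/N$ from $O\cup\bar O$.
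\end{itemize}
This set is closed, and it suffices to show that it is nowhere dense. Fix a table, with map $T$, and vary the $P_e$ using arcs much shorter than $1/N$. The other reflections of such a segment are then reflections of the fixed table.

For almost every pair $(P,P')$, only countably many lines $z\ni P$ satisfy $T^jz\ni P'$ for some $j$. This is Sard's theorem for the map which sends a line $z$, a point of $z$ and a point of $T^jz$ to these two points.

The same holds for returns to the same point, for almost every $P$. If $T^jz$ is transverse to $z$, apply Sard's theorem to $z\mapsto z\cap T^jz$. If $T^jz$ is the reverse of $z$, the segment has a perpendicular impact. Then $z$ lies on one of countably many smooth curves in $\A$, and Sard's theorem applies again. The case $T^jz=z$ does not occur, since $z$ enters the table at $P$ and $T^jz$ exits there.

So for almost all positions there are only countably many candidates for each half of the segment. If $\{e',e''\}\ne\{e^-,e^+\}$, some neighbour of $e$ is not involved. Moving it changes $n_e$ but not the candidates. For almost every position, the reflection law at $e$ then fails for all of them.

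Otherwise we may assume, by reversal, that $e'=e^-$ and $e''=e^+$. Fix $P_{e^-}$, $P_e$ and the line of $O$ leaving $e$. This fixes $n_e$, and leaves countably many candidates for the last line of the segment. Slide $P_{e^+}$ along the line of $O$ arriving there. Almost every position lies on no candidate other than this same line. It must have the same orientation, since both exit the table at $P_{e^+}$. So it belongs to $O$, which is excluded. Thus almost every choice of positions gives a table outside $\mathcal B_N$.
\end{proof}

\subsection{A rigid rotation}
\begin{proposition}\label{rigid}
Let $O$ be an elliptic orbit of a smooth table, with a simple impact and with Diophantine rotation angle. There are smooth perturbations, arbitrarily small in $C^2$ and supported arbitrarily close to that impact, after which the continuation of $O$ consists of centres of islands.
\end{proposition}

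We use Hamilton's implicit function theorem with quadratic error \cite[Theorem III.3.3.1]{H}. Let $S(\rho,f)$ be a smooth tame map of tame Fr\'echet spaces with $S(0,0)=0$. Suppose that $D_fS$ has a smooth tame right inverse, up to a smooth tame error which is bilinear in $S$ and in the right-hand side. Then $S(\rho,f)=0$ has solutions $f_\rho\to0$ for small $\rho$.

\begin{proof}
Let the simple impact be at $s=0$. Near the line leaving it, choose area-preserving coordinates $(x,y)$ in which $DT^q(0)$ is a rotation $R$, and in which the line $(x,y)$ starts at $s=cx+O(x^2+y^2)$.

For $G\in C^\infty[-5,5]$ perturb the table by $g(s)=\rho^2G(s/c\rho)$. Let $\Psi$ be the resulting map $T^q$ in the coordinates $(x,y)/\rho$, on the disc of radius $3$. It is smooth and tame in $(\rho,G)$, including $\rho=0$, and it equals $R$ at $(0,0)$. By the first variation of length, the vector field $\dot\Psi\circ\Psi^{-1}$ has Hamiltonian $m\,\dot G(x_*)$. Here $x_*$ is the rescaled starting point of a line. For $\rho=0$ we have $x_*=x$, and $m$ is a nonzero constant.

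A small function $S$ generates the area-preserving map $z^-\mapsto z^+$, where $z^\pm=z\pm\frac12X_S(z)$ and $X_S$ is the Hamiltonian field. Let $\Phi$ be generated by a function $U$ on the disc of radius $2$. Let $S(\rho,G,U)$ be the generating function of $\Phi^{-1}\Psi\Phi R^{-1}$, restricted to the closed unit disc, modulo constants. We want $S=0$.

The variation $\dot\Phi=D\Phi\cdot X_v$ corresponds to $\dot U(z)=v(z-\frac12X_U(z))$, and it gives
\[
\dot S(z)=v(R^{-1}z^-)-v(z^+)+\big(m\,\dot G(x_*)\big)\big(\Phi(z^+)\big).
\]
Replacing $z^\pm$ by $z$ makes an error of the permitted kind. So it suffices to solve
\[
v\circ R^{-1}-v+\big(m\,\dot G(x_*)\big)\circ\Phi=h
\]
tamely on the unit disc, and then to apply fixed extension operators. Since $R$ is Diophantine, Fourier expansion in the polar angle gives $v$ tamely, once the last two terms have equal means on every circle about the origin.

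Apply the Morse lemma in $y$, with $x_*\circ\Phi$ as a parameter, and then change this parameter. We obtain coordinates $(X,Y)$, close to the identity and tame in the data, such that $X^2+Y^2=x^2+y^2$ and $X$ is a function of $x_*\circ\Phi$. We seek $\dot G=\psi(X)$ with $\psi$ even. After division by a constant, the condition on the means becomes
\[
\mathcal L\psi(t):=\frac1{2\pi}\int_0^{2\pi}\psi(t\cos\vartheta)\,M(t\cos\vartheta,t\sin\vartheta)\,d\vartheta=\bar h(t),\qquad|t|\le1,
\]
where $M$ is close to $1$ and $\bar h$ is even. Apply the injective Abel operator
\[
\mathcal Af(t)=\frac d{dt}\Big(t\int_0^{\pi/2}f(t\sin\varphi)\sin\varphi\,d\varphi\Big).
\]
The resulting double integral is a mean over a hemisphere, on which the first coordinate $\sigma$ is uniformly distributed. Let $\bar M(t,\sigma)$ be the mean of $M(\pm t\sigma,\,t\sqrt{1-\sigma^2}\cos\beta)$ over the sign and over $\beta$. This function is smooth, and
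\[
\mathcal A\mathcal L\psi(t)=\frac d{dt}\Big(t\int_0^1\psi(t\sigma)\bar M\,d\sigma\Big)=\bar M(t,1)\psi(t)+\int_0^1\psi(t\sigma)\,(t\bar M_t-\sigma\bar M_\sigma)\,d\sigma .
\]
For $M$ close to $1$ in $C^2$, this operator is close to the identity on even continuous functions, and hence invertible. Differentiating in $t$ gives tame estimates for the inverse. This is the required right inverse.

Hamilton's theorem now gives $(G_\rho,U_\rho)\to0$ with $\Psi\Phi=\Phi R$ on the unit disc. Cut $G_\rho$ off outside $[-4,4]$. The corresponding $g$ has support of length $O(\rho)$, and $\|g\|_{C^2}=O(\|G_\rho\|_{C^2})\to0$.
\end{proof}

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem \ref{step}]
Take $O$ from Proposition \ref{elliptic}, with rotation angle $\omega$. An elliptic monodromy has no real eigenvector, so the simple impact is not conjugate to its next occurrence. Hence its curvature changes the trace with nonzero slope. We use this to arrange $\sin2\omega\ne0$, and then apply Proposition \ref{general}.

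Every orbit other than $O$ and $\bar O$ eventually avoids $E$. Hence, by $(\star)$:
\begin{itemize}
\item[$(\star\star)$] every line outside $D\cup O\cup\bar O$ has two non-conjugate forward impacts outside $K\cup E$.
\end{itemize}

Make $\omega$ Diophantine by a tiny change of curvature at a point $e\in E$, and apply Proposition \ref{rigid} there. This gives $\gamma'$ and an orbit $O'$. Let $D'$ be the union of $D$ with the islands of radius $r$ about $O'$ and about its reverse. As $O$ avoids $\partial K$, for small $r$ the impact set $K'$ is the union of $K$ and arcs of length $O(r)$ near $E$. We check $(\star)$ for a line $z\notin D'$ at distance $d$ from these two orbits.

Follow a line near $O'$ through three successive impacts near $e$. Since $\sin2\omega\ne0$, their displacements are, to first order, pairwise independent linear forms. So there is $d_0>0$, independent of the last two small perturbations, with the following property. For $0<d\le d_0$ the three impacts are pairwise non-conjugate, and two of them are displaced by at least $cd$. This proves $(\star)$ for $Cr\le d\le d_0$. The same argument applies near the reversed orbit.

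For $d\ge d_0$, condition $(\star)$ follows from $(\star\star)$ by the compactness argument of Lemma \ref{open}, provided the last two perturbations and $r$ are small enough.

Finally let $d\le Cr$. We choose $r$ last, so small that such $z$ lie in the region where the return map is a rotation. The orbit of $z$ is dense on an invariant circle of radius greater than $r$. On this circle the impact position $s$ near $e$ has a nondegenerate maximum, which lies outside $K'$. Suppose that all impacts near this maximum were conjugate. A single Jacobi field would then vanish at all of them. Its tangent vector is constant in polar coordinates, and it would annihilate $ds$ along an arc about the maximum. At the maximum this forces the vector to be tangent to the circle. So $s$ would be constant along the arc, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Approximate the given table by a smooth one. Lemma \ref{exponent}, with $D=\emptyset$, gives a nearby $C^{2,\alpha}$ table with positive exponent on a set of positive area. By \cite{K} it has a transverse homoclinic orbit, which persists under $C^2$-small changes of the table. Let $\gamma_0$ be a smooth table with such an orbit, and put $D_0=\emptyset$.

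Let $V_1,V_2,\dots$ run through a countable basis of the space of lines, each member occurring infinitely often. If $V_n$ meets the phase cylinder of $\gamma_{n-1}$ outside $D_{n-1}$, apply Theorem \ref{step} to that intersection to get $(\gamma_n,D_n)$. Otherwise change nothing. Take the perturbations so small that $\gamma_n$ converges in $C^2$ to a table $\gamma$ in the prescribed neighbourhood, and the homoclinic orbit survives. This gives (c).

The limit agrees with $\gamma_n$ on the impact set of $D_n$, so its billiard map agrees with that of $\gamma_n$ on $D_n$. By construction, the interiors of the islands are disjoint and have dense union in $\A$. The interiors of their impact arcs are therefore dense in $\gamma$, which gives (b).

On each island take the function $\exp(-1/(1-I))$, where $I\in[0,1)$ is the normalized squared radius, in charts transported by $T$. Extend it by zero, and let $F_n$ be the sum of these functions over the islands added at stage $n$. It is smooth and invariant. For $c_n>0$ decreasing fast enough, $F=\sum c_nF_n$ is a $C^\infty$ first integral. Its differential is nonzero in the interior of every island, except at the centre. This proves (a).

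On an invariant circle in an island, a nonzero vector which is constant in polar coordinates makes a full turn, while $ds$ has no zeros in the island. So every nonzero Jacobi field along a dense orbit of the circle changes sign. A locally maximizing orbit carries a positive Jacobi field \cite[Theorem 1.1]{BT}. Hence $\mathcal M$ misses an open dense set, which proves (d).
\end{proof}

\end{document}
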